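\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{result}[definition]{Result}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\OM}{\Omega}
\newcommand{\cl}{\overline{\Omega}}
\newcommand{\bdy}{\partial}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\smoo}{\mathcal{C}}
\newcommand{\koba}{\mathsf{k}_{\Omega}}
\newcommand{\dkoba}{\kappa_{\Omega}}
\newcommand{\levi}{\mathscr{L}}
\newcommand{\hgt}{\mathsf{ht}}
\newcommand{\rch}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
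\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\rprt}{Re}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Wolff--Denjoy theorems for smoothly bounded domains]{Visibility without pseudoconvexity, Levi faces, and a Wolff--Denjoy theorem for all smoothly bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Wolff--Denjoy theorem for every bounded domain in $\C^n$ with smooth boundary. If a holomorphic self-map has no relatively compact orbit, then all its orbits accumulate on a single \emph{Levi face}: a set that is either one point, or consists of points of infinite type at distance zero from each other for the Levi form. We do not assume convexity, pseudoconvexity, tautness, completeness or finite type. In particular, the iterates converge to a single boundary point on every bounded domain with real-analytic boundary. We show that the same is true on all bounded Lipschitz domains that are piecewise of finite type. A family of pseudoconvex examples shows that an orbit can accumulate on the whole of a Levi face, and that this face can be any polynomially convex continuum. The domains considered are, in general, not visibility domains. Our proofs rest on a form of visibility in which the compact set is replaced by a set that is relatively compact only in the envelope of holomorphy.
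\end{abstract}

\keywords{Kobayashi distance, visibility, finite type, envelope of holomorphy, Wolff--Denjoy theorem}
\subjclass[2020]{Primary: 32H50, 32F45; Secondary: 32T25, 32D10}

\maketitle

\section{Introduction and statement of main results}\label{S:intro}

This work takes its cue from a theorem of Bharali and Maitra \cite{BM}, who showed that the Wolff--Denjoy phenomenon is a consequence of a single geometric property of the Kobayashi distance. A bounded domain $\OM\subset\C^n$ is a \emph{visibility domain} if almost-geodesics whose end-points approach two distinct boundary points must meet a fixed compact subset of $\OM$. If $\OM$ is a taut visibility domain and $F:\OM\to\OM$ is holomorphic, then, by \cite{BM}, either the orbits of $F$ are relatively compact or the iterates $F^\nu$ converge to one boundary point. This contains the theorem of Bharali--Zimmer \cite{BZ} for taut Goldilocks domains, hence for pseudoconvex domains of finite type.

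Even among domains with $\smoo^\infty$ boundary, two large classes lie beyond the reach of visibility.
\begin{enumerate}
\item[$(a)$] \emph{Domains that are not pseudoconvex.} No such domain is a visibility domain, by a theorem of Nikolov--\"Okten--Thomas \cite{NOT}, and none is taut.
\item[$(b)$] \emph{Domains whose boundary is very flat along a continuum.} Here the iterates need not converge, even if the domain is convex and its boundary contains no analytic disc, as Bracci--\"Okten \cite{BO1} have shown.
\end{enumerate}
This raises the question: what is the Wolff--Denjoy theorem for an \textbf{arbitrary} smoothly bounded domain? The object to be described is the \emph{target set} $T(F)$, the set of all limit points of all orbits $(F^\nu(z))_{\nu\geq1}$, $z\in\OM$.

For convex domains there is an answer. If $F$ has no fixed point, then $T(F)$ lies in one complex tangent hyperplane: see Abate--Raissy \cite{AR} for $\smoo^2$ boundaries and Zimmer \cite{Zi} for $\smoo^{1,\alpha}$ boundaries. Without convexity, Karlsson \cite{Ka1} located the target set in terms of his ``stars at infinity'', for $\smoo^2$ domains that are Kobayashi complete. However, stars are defined by the Kobayashi distance, and identifying them is itself a problem \cite[Question~D]{Ka2}. Moreover, completeness always fails in case $(a)$, and Edigarian \cite{Ed} has shown that it can fail for smoothly bounded pseudoconvex domains. We give an answer that involves only the Levi geometry of $\bdy\OM$ and requires no hypothesis beyond smoothness. Throughout, $n\geq2$, and ``smooth'' means $\smoo^\infty$.

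\subsection{A Wolff--Denjoy theorem for all smoothly bounded domains}
Let $\OM$ be a bounded domain with smooth boundary and let $r$ be a defining function. For $\xi\in\bdy\OM$ and $v\in\C^n$, write $v=v_H+v_N$, where $v_H$ is complex tangential at $\xi$ and $v_N$ is orthogonal to the complex tangent space. With $\levi(r)$ denoting the Levi form, put
\[
 \mathfrak{s}(\xi;v):=\|v_N\|+|\levi(r)(\xi;v_H)|^{1/2}.
\]
The \emph{Levi length} of a piecewise $\smoo^1$ curve $\gamma$ in $\bdy\OM$ is $\int\mathfrak{s}(\gamma(t);\gamma'(t))\,dt$. A change of $r$ alters it by a bounded factor. Let $\bdy_\infty\OM$ be the set of points of infinite D'Angelo type, which is closed \cite{DA}.

\begin{definition}\label{D:face}
Write $\xi\sim\eta$ if either $\xi=\eta$ or, for every $\eps>0$, there is a curve in $\bdy\OM$ from $\xi$ to $\eta$ that has Levi length less than $\eps$ and stays within distance $\eps$ of $\bdy_\infty\OM$. The classes of this equivalence relation are the \emph{Levi faces} of $\OM$.
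\end{definition}

A point of finite type is a Levi face by itself, and any analytic disc in $\bdy\OM$ lies in one Levi face. If $\OM$ is convex, each Levi face lies in a complex tangent hyperplane (Remark~\ref{Rk:convex}). Our main result is:

\begin{theorem}\label{T:smooth}
Let $\OM\subset\C^n$ be any bounded domain with smooth boundary, and let $F:\OM\to\OM$ be holomorphic. Then exactly one of the following holds:
\begin{enumerate}
\item $F$ has an orbit that is relatively compact in $\OM$; or
\item $(F^\nu)_{\nu\geq1}$ is compactly divergent, and $T(F)$ is contained in a single Levi face of $\OM$.
\end{enumerate}
\end{theorem}

\subsection{Convergence to a point}
Near a point of finite type we can also allow corners.

\begin{definition}\label{D:type}
Let $\OM$ be any domain. We say that $p\in\bdy\OM$ is \emph{of finite type} if there are a smooth real-valued function $r$ near $p$ that vanishes on $\bdy\OM$, and a positive integer $\tau$, such that
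\[
 \ord_0(r\circ\gamma)\leq \tau\,\ord_0(\gamma-p)
\]
for every non-constant holomorphic germ $\gamma:(\C,0)\to(\C^n,p)$.
\end{definition}

We do not require that $dr(p)\neq0$. For smooth boundaries this is D'Angelo's notion. By multiplying defining functions, one sees that the condition also holds if $\bdy\OM$ is contained, near $p$, in a finite union of smooth hypersurfaces of finite type.

\begin{theorem}\label{T:point}
Let $\OM\subset\C^n$ be a bounded domain with Lipschitz boundary, and let $F:\OM\to\OM$ be a holomorphic map with no relatively compact orbit. If $T(F)$ contains a point $\xi$ of finite type, then $F^\nu\to\xi$ uniformly on compact subsets of $\OM$.
\end{theorem}

\begin{corollary}\label{C:analytic}
Let $\OM\subset\C^n$ be a bounded domain with real-analytic boundary or, more generally, a bounded Lipschitz domain all of whose boundary points are of finite type. Let $F:\OM\to\OM$ be holomorphic. Then exactly one of the following holds:
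\begin{enumerate}
\item $F$ has an orbit that is relatively compact in $\OM$; or
\item there is a $\xi\in\bdy\OM$ such that $F^\nu\to\xi$ uniformly on compact subsets of $\OM$.
\end{enumerate}
\end{corollary}

For smooth \emph{pseudoconvex} domains of finite type, this is \cite[Corollary~2.11]{BZ}. On a taut domain, (1) implies that all orbits are relatively compact \cite{Ab}. That is false in the generality of Corollary~\ref{C:analytic}. Consider
\[
 \OM=\{(z,w)\in\C^2\mid |z|^2+|w|^2<1,\ \rprt w<|z|^2\},\qquad F(z,w)=(z,w/2).
\]
The orbits with $z\neq0$ converge in $\OM$, while those with $z=0$ converge to the boundary point $(0,0)$.

\subsection{A family of examples, and visibility}
In Theorem~\ref{T:smooth}, the Levi face cannot in general be replaced by a smaller set.

\begin{theorem}\label{T:examples}
Let $K\subset\C^{n-1}$ be a non-empty, compact, connected, polynomially convex set. There exist a bounded pseudoconvex domain $\OM\subset\C^n$ with smooth boundary, strongly pseudoconvex away from $K\times\bdy\D$, and a holomorphic map $F:\OM\to\OM$ such that $K\times\{1\}$ is a Levi face of $\OM$ and $T(F)=K\times\{1\}$.
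\end{theorem}

Since $K$ need not contain any rectifiable arc, this also explains why Definition~\ref{D:face} uses curves of small Levi length rather than curves of Levi length zero. We do not claim that every non-trivial Levi face of every domain carries a non-convergent orbit. In particular, we do not obtain a necessary and sufficient condition for convergence on a given domain.

On pseudoconvex domains, the Levi faces are also the only possible obstruction to visibility. (Almost-geodesics are recalled in Section~\ref{S:prelim}.)

\begin{theorem}\label{T:visible}
Let $\OM$ be a bounded pseudoconvex domain with smooth boundary, and let $\xi,\eta\in\bdy\OM$ lie in different Levi faces. Then $\xi$ and $\eta$ have neighbourhoods $V$ and $W$ with the following property: for all $\lambda\geq1$ and $\kappa\geq0$, some compact subset of $\OM$ meets every $(\lambda,\kappa)$-almost-geodesic from $V\cap\OM$ to $W\cap\OM$. If all Levi faces are points, then $\OM$ is a visibility domain in the sense of \cite{BM}.
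\end{theorem}

The closest earlier results are those of Chandel--Maitra--Sarkar \cite{CMS}, where the exceptional part of the boundary is required to be highly disconnected, and the results for convex domains of Bracci--Nikolov--Thomas \cite{BNT}, \"Okten \cite{Ok} and Nikolov \cite{Ni}. See \cite{BO2} for a survey of the convex case.

\subsection{The underlying theorem}
The method of \cite{BZ,BM} bounds the derivative of an analytic disc in terms of the distance from its \emph{centre} to the boundary. Near a pseudoconcave point no useful bound of this kind exists. We use instead the largest distance attained by the disc. Let $\delta(z):=\dist(z,\C^n\setminus\OM)$, and define the \emph{height} of $\varphi\in\hol(\D;\OM)$ by
\[
 \hgt(\varphi):=\max_{|\zeta|\leq1/2}\delta(\varphi(\zeta)).
\]
For a Lipschitz function $u$, write $Du(z;v):=\limsup_{\R\ni t\to0}|u(z+tv)-u(z)|/|t|$.

\begin{definition}\label{D:flat}
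A Lipschitz function $u:\cl\to\R$ is \emph{disc-flat} if there is a non-decreasing function $\omega:(0,\infty)\to(0,\infty)$, with $\int_0^1\omega(t)\,dt/t<\infty$, such that
\[
 Du(\varphi(0);\varphi'(0))\leq\omega(\hgt(\varphi))\quad\forall\varphi\in\hol(\D;\OM).
\]
\end{definition}

\begin{theorem}\label{T:general}
Let $\OM\subset\C^n$ be a bounded domain with Lipschitz boundary, and let $F:\OM\to\OM$ be a holomorphic map with no relatively compact orbit. Then $(F^\nu)_{\nu\geq1}$ is compactly divergent and, for every disc-flat function $u$, the sequence $u\circ F^\nu$ converges to a constant, uniformly on compact subsets of $\OM$.
\end{theorem}

The proof has three parts.
\begin{enumerate}
\item[$(i)$] An almost-geodesic along which $u$ changes by a definite amount must pass through the centre of a disc of definite height.
\item[$(ii)$] The set $E$ of such centres need not be relatively compact in $\OM$, but it stays away from the boundary of the envelope of holomorphy. Hence the iterates behave on $E$ as they do on a compact set.
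\item[$(iii)$] If $u$ had two limit values along an orbit, then the Kobayashi distance from the orbit to $E$ could be lowered by a fixed amount infinitely many times in succession.
\end{enumerate}
Parts $(i)$ and $(ii)$ are proved in Section~\ref{S:vis}, and disc-flat functions are constructed in Section~\ref{S:flat}. Part $(iii)$ and the Wolff--Denjoy theorems are in Section~\ref{S:WD}. The examples are in Section~\ref{S:ex}.

\section{Technical preliminaries}\label{S:prelim}

\subsection{Common notations}
We write $\D$ for the unit disc, $\|\cdot\|$ for the Euclidean norm and $B(p,s)$ for a Euclidean ball. The Kobayashi distance and metric of $\OM$ are $\koba$ and $\dkoba$, and $o\in\OM$ is a fixed base point. We set $\koba(z,E):=\inf_{y\in E}\koba(z,y)$ and $\osc_Ef:=\sup_Ef-\inf_Ef$. The notations $X\lesssim Y$ and $X=O(Y)$ mean that $|X|\leq CY$, with $C$ independent of the disc or point under consideration.

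\subsection{Facts relating to the Kobayashi distance}
On a bounded domain, $\koba$ induces the usual topology and dominates a multiple of the Euclidean distance, and $\dkoba(z;v)\leq\|v\|/\delta(z)$. A \emph{$(\lambda,\kappa)$-almost-geodesic} is an absolutely continuous curve $\sigma:[a,b]\to\OM$ such that $\dkoba(\sigma;\sigma')\leq\lambda$ almost everywhere and
\[
 \lambda^{-1}|s-t|-\kappa\leq\koba(\sigma(s),\sigma(t))\leq\lambda|s-t|+\kappa\quad\forall s,t\in[a,b].
\]

\begin{result}[{\cite[Proposition~4.4]{BZ}}]\label{R:geod}
For every $\kappa>0$, any two points of a bounded domain are joined by a $(1,\kappa)$-almost-geodesic.
\end{result}

\subsection{Facts relating to envelopes of holomorphy and to finite type}
The envelope of holomorphy of $\OM$ is a pseudoconvex Riemann domain over $\C^n$ containing $\OM$. Every bounded holomorphic function on $\OM$ extends to it with the same bound. For $z\in\OM$, let $d(z)$ be the Euclidean boundary distance of $z$ \emph{in the envelope}. The following facts are classical; see, for instance, \cite[Section~5.4]{Ho}.

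\begin{result}\label{R:env}
Let $\OM$ be a bounded domain. Then:
\begin{enumerate}
\item $\delta\leq d<\infty$, and $d=\delta$ if $\OM$ is pseudoconvex;
\item $|d(z)-d(w)|$ is at most the length of any path in $\OM$ from $z$ to $w$;
\item $-\log d$ is plurisubharmonic on $\OM$;
\item $\|f'(z)\|\leq\sup_\OM|f|/d(z)$ for every bounded holomorphic function $f$ on $\OM$.
\end{enumerate}
\end{result}

Let $\hol_n$ be the ring of holomorphic germs at $0\in\C^n$, with maximal ideal $\mathfrak m$.

\begin{result}[{D'Angelo \cite[Theorem~2.7]{DA}}]\label{R:mult}
Let $I\subset\mathfrak m$ be an ideal. If $\min_{f\in I}\ord_0(f\circ\gamma)\leq\tau\ord_0\gamma$ for every non-constant germ $\gamma:(\C,0)\to(\C^n,0)$, then $\dim_\C\hol_n/I\leq\tau^n$.
\end{result}

We shall also need a standard interpolation inequality.

\begin{lemma}\label{L:interp}
Let $g$ be a function on $\{|\zeta|\leq s\}$ whose $\smoo^{2m}$-norm is at most $C$, and suppose that $|g|\leq C\eta$, where $0<\eta\leq1$. Then all derivatives of $g$ at $0$ of order at most $m$ are $O(\eta^{1/2})$, with constants depending only on $s$, $m$ and $C$.
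\end{lemma}
\begin{proof}
The Taylor polynomial of $g$ of degree $2m-1$ is $O(\eta)$ on the disc of radius $s\eta^{1/2m}$. Rescale, and use the equivalence of norms on polynomials of bounded degree: its coefficients of degree $k$ are $O(\eta^{1-k/2m})$.
\end{proof}

\subsection{Facts relating to Lipschitz domains}
Let $\OM$ be a bounded domain with Lipschitz boundary, i.e., locally the region above a Lipschitz graph. There are constants $c_0,\eps_0\in(0,1)$ such that to each $p\in\cl$ corresponds a unit vector $e=e_p$ with
\begin{equation}\label{E:cone}
 \delta(z+te)\geq c_0t\quad\text{for all } z\in\cl\cap B(p,\eps_0)\text{ and }0<t\leq\eps_0.
\end{equation}
Define
\[
 \rch(z):=\sup\{\hgt(\varphi)\mid\varphi\in\hol(\D;\OM),\ \varphi(0)=z\},\qquad E_c:=\{z\in\OM\mid\rch(z)\geq c\}.
\]
Since $\rch\geq\delta$, every compact subset of $\OM$ lies in some $E_c$ with $c>0$.

\begin{lemma}\label{L:lip}
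Let $\OM$ be a bounded Lipschitz domain.
\begin{enumerate}
\item There is an $A\geq1$ such that $\rch(z)\leq A\exp(-\koba(o,z)/A)$ for all $z\in\OM$.
\item The function $d$ extends to a Lipschitz function on $\cl$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $w\in\OM$ and $e=e_w$. For $0\leq t\leq\eps_0$,
\[
 \delta(w+te)\geq\max(c_0t,\ \delta(w)-t)\geq (c_0/3)(\delta(w)+t).
\]
Hence $\koba(w,w+\eps_0e)\leq(3/c_0)\log(1+\eps_0/\delta(w))$. The point $w+\eps_0e$ lies in the compact set $\{\delta\geq c_0\eps_0\}$. So $\koba(o,w)\leq C\log(C/\delta(w))$ for a constant $C$. If $w=\varphi(\zeta)$ with $\varphi(0)=z$ and $|\zeta|\leq1/2$, then $\koba(o,z)\leq\koba(o,w)+1$, and (1) follows.

(2) Let $z,w\in\OM$ be distinct, with $t:=2\|z-w\|/c_0\leq\eps_0$, and let $e=e_z$. By \eqref{E:cone}, the polygonal path with vertices $z$, $z+te$, $w+te$, $w$ lies in $\OM$. Its length is $O(\|z-w\|)$. Result~\ref{R:env}-(2) now gives (2).
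\end{proof}

\section{A form of visibility for Lipschitz domains}\label{S:vis}

In this section $\OM$ is a bounded Lipschitz domain, $u$ is disc-flat, and $\omega$ is as in Definition~\ref{D:flat}. Note that $\omega(t)\to0$ as $t\to0$. By the definition of $\dkoba$, we have $Du(z;v)\leq\omega(\rch(z))\,\dkoba(z;v)$. As $u$ is Lipschitz, for any $(\lambda,\kappa)$-almost-geodesic $\sigma$ the function $u\circ\sigma$ is absolutely continuous and
\begin{equation}\label{E:speed}
 |(u\circ\sigma)'(t)|\leq\lambda\,\omega\big(\rch(\sigma(t))\big)\quad\text{for almost every }t.
\end{equation}
The next estimate follows the pattern of \cite[Theorem~1.4]{BZ} and of the General Visibility Lemma of \cite{BM}, with $\rch$ in place of $\delta$.

\begin{proposition}\label{P:vis}
Given $\lambda\geq1$, $\kappa\geq0$ and $\theta>0$, there is a $c>0$ such that every $(\lambda,\kappa)$-almost-geodesic $\sigma:[a,b]\to\OM$ with $|u(\sigma(a))-u(\sigma(b))|\geq\theta$ meets $E_c$.
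\end{proposition}
\begin{proof}
Suppose that $\sigma$ does not meet $E_c$. Let $t_0$ minimize $\koba(o,\sigma(t))$. For every $t\in[a,b]$,
\[
 \lambda^{-1}|t-t_0|-\kappa\leq\koba(\sigma(t),\sigma(t_0))\leq2\,\koba(o,\sigma(t)).
\]
By Lemma~\ref{L:lip}-(1), $\rch(\sigma(t))\leq A'\exp(-|t-t_0|/2\lambda A)$, where $A':=A\exp(\kappa/2A)$. So \eqref{E:speed} gives
\[
 |u(\sigma(a))-u(\sigma(b))|\leq2\lambda\int_0^\infty\omega\Big(\min\big(c,\,A'\exp(-s/2\lambda A)\big)\Big)\,ds.
\]
The function $s\mapsto\omega(A'\exp(-s/2\lambda A))$ is integrable, by the hypothesis on $\omega$. By dominated convergence, the right-hand side is less than $\theta$ when $c$ is small.
\end{proof}

We shall use this in the following form.

\begin{corollary}\label{C:gap}
For every $\theta>0$ there are $c,\mu>0$ such that, for all $z,w\in\OM$,
\[
 |u(z)-u(w)|\geq2\theta\quad\Longrightarrow\quad\koba(z,E_c)\leq\koba(z,w)-\mu.
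\]
\end{corollary}
\begin{proof}
Let $c$ be given by Proposition~\ref{P:vis} for $\lambda=\kappa=1$, and put $\mu:=\theta/\omega(\operatorname{diam}\OM)$. Fix $\eps\in(0,1)$, and let $\sigma:[0,b]\to\OM$ be a $(1,\eps)$-almost-geodesic from $z$ to $w$. Then $b\leq\koba(z,w)+\eps$. Choose $t_1$ with $|u(\sigma(t_1))-u(z)|=\theta$. By Proposition~\ref{P:vis}, $\sigma(t)\in E_c$ for some $t\leq t_1$. Since $|u(\sigma(t_1))-u(w)|\geq\theta$, \eqref{E:speed} shows that $b-t_1\geq\mu$. Therefore
\[
 \koba(z,E_c)\leq t+\eps\leq b-\mu+\eps\leq\koba(z,w)-\mu+2\eps .
\]
Now let $\eps\to0$.
\end{proof}

The sets $E_c$ may reach the boundary of $\OM$. They do so, for small $c$, at any strongly pseudoconcave point. The next result shows that they do not reach the boundary of the envelope. The device of translating the boundary distance goes back to Kerzman--Rosay \cite{KR}.

\begin{proposition}\label{P:env}
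For every $c>0$, we have $\inf_{E_c}d>0$.
\end{proposition}
\begin{proof}
If not, there are $\varphi_j\in\hol(\D;\OM)$ with $\hgt(\varphi_j)\geq c/2$ and $d(\varphi_j(0))\to0$. By Montel's theorem, we may assume that $\varphi_j$ converges locally uniformly to a holomorphic map $\varphi:\D\to\cl$. Then $\delta(\varphi(\zeta))\geq c/2$ for some $\zeta$. Extend $d$ to $\cl$ by Lemma~\ref{L:lip}-(2), and let $\Lambda>0$ be a Lipschitz constant for it. The set
\[
 Z:=\{\zeta\in\D\mid d(\varphi(\zeta))=0\}
\]
is closed in $\D$ and contains $0$. It is not all of $\D$, since $d\geq\delta$. We obtain a contradiction by showing that $Z$ is open.

Let $\zeta_0\in Z$, $p:=\varphi(\zeta_0)$ and $e:=e_p$. Choose a disc $\Delta\Subset\D$ centred at $\zeta_0$ with $\varphi(\overline\Delta)\subset B(p,\eps_0)$. For $0<t\leq\eps_0$, put
\[
 v_t(\zeta):=\log(c_0t)-\log d(\varphi(\zeta)+te),\qquad\zeta\in\Delta.
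\]
By \eqref{E:cone} and Result~\ref{R:env}, $v_t$ is subharmonic and $v_t\leq0$. Since $d(p+te)\leq\Lambda t$, we have $v_t(\zeta_0)\geq\log(c_0/\Lambda)$. So the mean of $v_t$ over $\Delta$ is bounded below independently of $t$.

If $d\circ\varphi$ were positive somewhere in $\Delta$, then $v_t$ would tend to $-\infty$ uniformly on a non-empty open subset of $\Delta$ as $t\to0$. Because $v_t\leq0$, its mean would tend to $-\infty$ too. Hence $\Delta\subset Z$.
\end{proof}

\begin{proposition}\label{P:osc}
Let $(G_\nu)_{\nu\geq1}$ be a compactly divergent sequence in $\hol(\OM;\OM)$. Then $\osc_{E_c}(u\circ G_\nu)\to0$ for every $c>0$ such that $E_c\neq\varnothing$.
\end{proposition}
\begin{proof}
We first prove this with a compact set $L\subset\OM$ in place of $E_c$. There are $s,\ell>0$ such that any two points of $L$ are joined by a piecewise $\smoo^1$ path in $\{\delta\geq2s\}$ of length at most $\ell$. By compact divergence,
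\[
 \eta_\nu:=\max\{\delta(G_\nu(z))\mid\delta(z)\geq s\}\longrightarrow0.
\]
If $\delta(z)\geq2s$ and $\|v\|=1$, then the disc $\zeta\mapsto G_\nu(z+s\zeta v)$ has height at most $\eta_\nu$. Thus $D(u\circ G_\nu)(z;v)\leq\omega(\eta_\nu)/s$, and $\osc_L(u\circ G_\nu)\leq\ell\,\omega(\eta_\nu)/s\to0$.

By Proposition~\ref{P:env}, there is a $c'\in(0,\eps_0)$ such that $d\geq2c'$ on $E_c$. Let $z\in E_c$ and $0<t\leq c'$. The segment from $z$ to $z+te_z$ lies in $\OM$, and $d\geq c'$ on it by Result~\ref{R:env}-(2). By Result~\ref{R:env}-(4),
\[
 |u(G_\nu(z))-u(G_\nu(z+te_z))|\leq Ct,
\]
where $C$ is independent of $z$, $t$ and $\nu$. The point $z+te_z$ lies in the compact set $\{\delta\geq c_0t\}$. By the first paragraph, $\limsup_\nu\osc_{E_c}(u\circ G_\nu)\leq2Ct$. Let $t\to0$.
\end{proof}

\section{Disc-flat functions exist}\label{S:flat}

\subsection{Points of finite type}
The next proposition says that, near a point of finite type, a disc that stays close to the boundary has small derivative. Its proof uses D'Angelo's family of ideals \cite{DA}. Edigarian \cite[Section~3]{Ed} combined these ideals with finite-jet estimates to bound the Kobayashi metric of smooth pseudoconvex domains of finite type. We follow that scheme. Once the estimate is phrased in terms of heights, neither pseudoconvexity nor smoothness of $\bdy\OM$ plays a role.

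\begin{proposition}\label{P:type}
Let $\OM$ be a bounded domain and let $p\in\bdy\OM$ be of finite type. There are a neighbourhood $V$ of $p$ and constants $C,a>0$ such that
\[
 \|\varphi'(0)\|\leq C\,\hgt(\varphi)^a\quad\text{for all }\varphi\in\hol(\D;\OM)\text{ with }\varphi(0)\in V.
\]
\end{proposition}
\begin{proof}
Let $r$ and $\tau$ be as in Definition~\ref{D:type}. Put $N:=\tau^n$ and $m:=2N$.

\smallskip
\noindent\textbf{Step 1.} \emph{A family of ideals.}
For $z$ near $p$, let $P_z(y)$ be the Taylor polynomial of degree $m$ of $y\mapsto r(z+y)-r(z)$. As $P_z$ is real, separating its pure and mixed terms gives
\[
 P_z(y)=2\rprt q_z(y)+\rprt\sum_{1\leq|\beta|\leq m}a_{z,\beta}(y)\,\overline{y^\beta},
\]
where $q_z$ and $a_{z,\beta}$ are holomorphic polynomials that vanish at $0$ and depend continuously on $z$. Let $M$ be the number of multi-indices $\beta$ in this sum; note that $M\geq N$. Define $\C^M$-valued polynomials $f_z,g_z$ by $f_{z,\beta}:=(a_{z,\beta}+y^\beta)/2$ and $g_{z,\beta}:=(a_{z,\beta}-y^\beta)/2$. For every unitary $M\times M$ matrix $U$,
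\begin{equation}\label{E:decomp}
 P_z=2\rprt q_z+\|f_z\|^2-\|g_z\|^2=2\rprt q_z+\rprt\langle f_z-Ug_z,\,f_z+Ug_z\rangle .
\end{equation}
Let $\Gamma_0(z,U),\dots,\Gamma_M(z,U)$ denote $q_z$ and the components of $f_z-Ug_z$, and let $I(z,U)\subset\mathfrak m$ be the ideal they generate.

Suppose that all the $\Gamma_l(p,U)$ vanish to order greater than $\tau\ord_0\gamma$ along a non-constant germ $\gamma$ through $0$. By \eqref{E:decomp}, so does $P_p$. Since $m\geq\tau$, so does $r(p+\,\cdot\,)$, contrary to Definition~\ref{D:type}. Thus Result~\ref{R:mult} gives
\begin{equation}\label{E:codim}
 \dim_\C\hol_n/I(p,U)\leq N\quad\text{for every }U.
\end{equation}

\smallskip
\noindent\textbf{Step 2.} \emph{A uniform polynomial relation.}
We claim that for every $z$ near $p$, every $U$ and every $i\in\{1,\dots,n\}$, there is a relation
\begin{equation}\label{E:relation}
 \sum_{k=0}^Nc_k\,y_i^k\equiv\sum_{l=0}^Mb_l\,\Gamma_l(z,U)\pmod{\mathfrak m^{N+1}},\qquad\max_k|c_k|=1,
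\end{equation}
in which the $b_l$ are polynomials of degree at most $N$ with coefficients bounded independently of $z$ and $U$.

Let $J:=\hol_n/\mathfrak m^{N+1}$, and let $\Phi_{z,U}:J^{M+1}\to J$ be the linear map $b\mapsto\sum_lb_l\Gamma_l(z,U)$. Fix $U_0$. By \eqref{E:codim}, the image of $\Phi_{p,U_0}$ has a complement $J_0$ of dimension at most $N$. So the map
\[
 J^{M+1}\times J_0\longrightarrow J,\qquad (b,x)\longmapsto\Phi_{z,U}(b)+x,
\]
is surjective at $(z,U)=(p,U_0)$. It is therefore surjective, with a uniformly bounded right inverse, for $(z,U)$ near $(p,U_0)$. Write $y_i^k=\Phi_{z,U}(b^{(k)})+x_k$ for $0\leq k\leq N$, with the $b^{(k)}$ bounded. The $N+1$ vectors $x_k\in J_0$ satisfy a relation $\sum c_kx_k=0$ with $\max|c_k|=1$. This gives \eqref{E:relation} near $(p,U_0)$. The claim follows by compactness of the unitary group.

\smallskip
\noindent\textbf{Step 3.} \emph{Choosing $U$ for a given disc.}
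Let $\varphi\in\hol(\D;\OM)$ with $z:=\varphi(0)$ near $p$, and let $\eta:=\hgt(\varphi)$. By Cauchy's estimates, each derivative of $\varphi$ is bounded on $\{|\zeta|\leq1/2\}$ independently of $\varphi$. In particular, we may assume that $\eta\leq1$. Also, $r\circ\varphi$ is defined, and has bounded $\smoo^{2m}$-norm, on a disc of fixed radius $s\leq1/2$. As $r$ vanishes on $\bdy\OM$, we have $|r|\lesssim\delta$ in $\OM$ near $p$. So $|r\circ\varphi|\lesssim\eta$ on that disc, if $s$ is small.

Put $y(\zeta):=\varphi(\zeta)-z$. The functions $r\circ\varphi-r(z)$ and $P_z\circ y$ have the same Taylor coefficients at $0$ up to degree $m$. By Lemma~\ref{L:interp}, these coefficients are $O(\eta^{1/2})$.

Let $X$ and $Y$ be the $M\times N$ matrices whose $j$-th columns are the coefficients of $\zeta^j$ in $f_z\circ y$ and $g_z\circ y$, respectively. Let $1\leq j,k\leq N$. By \eqref{E:decomp}, the coefficient of $\zeta^j$ in $P_z\circ y$ is that of $q_z\circ y$, while the coefficient of $\zeta^j\overline{\zeta}{}^k$ is the $(k,j)$ entry of $X^*X-Y^*Y$. Hence $\|X^*X-Y^*Y\|\lesssim\eta^{1/2}$. The inequality $\|S_1^{1/2}-S_2^{1/2}\|\leq\|S_1-S_2\|^{1/2}$ for positive semidefinite matrices gives
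\[
 \|(X^*X)^{1/2}-(Y^*Y)^{1/2}\|\lesssim\eta^{1/4}.
\]
Since $M\geq N$, there are polar decompositions $X=U_1(X^*X)^{1/2}$ and $Y=U_2(Y^*Y)^{1/2}$ with isometries $U_1,U_2:\C^N\to\C^M$. Choose a unitary $U$ with $UU_2=U_1$. Then $\|X-UY\|\lesssim\eta^{1/4}$. For this $U$, therefore, the Taylor coefficients of every $\Gamma_l(z,U)\circ y$ up to degree $N$ are $O(\eta^{1/4})$.

\smallskip
\noindent\textbf{Step 4.} \emph{Conclusion.}
Fix $i$, and suppose that $x:=y_i'(0)\neq0$. Substitute $y=y(\zeta)$ in \eqref{E:relation}. For $k\leq N$, the coefficient of $\zeta^k$ on the left is $c_kx^k+\sum_{j<k}c_j\,O(1)$, and on the right it is $O(\eta^{1/4})$. Thus
\[
 |c_k|\,|x|^k\lesssim\eta^{1/4}+\sum_{j<k}|c_j|.
\]
As $|x|$ is bounded, induction on $k$ yields $|c_k|\lesssim\eta^{1/4}|x|^{-k(k+1)/2}$. Some $|c_k|$ equals $1$. Hence $|x|^{N(N+1)/2}\lesssim\eta^{1/4}$, and the proposition holds with $a=1/(2N(N+1))$.
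\end{proof}

\subsection{Separating Levi faces}

\begin{proposition}\label{P:sep}
Let $\OM$ be a bounded domain with smooth boundary. If $\xi,\eta\in\bdy\OM$ lie in different Levi faces, then $u(\xi)\neq u(\eta)$ for some disc-flat function $u$.
\end{proposition}
\begin{proof}
Fix an $\eps>0$ for which no curve as in Definition~\ref{D:face} joins $\xi$ to $\eta$. Let $\psi:\bdy\OM\to[0,1]$ be continuous, equal to $0$ where $\dist(\cdot,\bdy_\infty\OM)\leq\eps/4$ and equal to $1$ where $\dist(\cdot,\bdy_\infty\OM)\geq\eps/2$. (If $\bdy_\infty\OM$ is empty, then $\psi\equiv1$.) For $x\in\bdy\OM$, put
\[
 \varrho(x):=\min\Big(1,\ \inf_\gamma\int\big(\mathfrak{s}(\gamma;\gamma')+\psi(\gamma)\|\gamma'\|\big)\,dt\Big),
\]
the infimum being taken over all piecewise $\smoo^1$ curves in $\bdy\OM$ from $\xi$ to $x$. The function $\varrho$ is Lipschitz and $\varrho(\xi)=0$.

We claim that $\varrho(\eta)>0$. Otherwise, the integral is less than $\min(\eps/2,\|\xi-\eta\|)$ for some curve from $\xi$ to $\eta$. This curve cannot lie entirely in $\{\psi=1\}$, so it has a point at distance less than $\eps/2$ from $\bdy_\infty\OM$. To reach distance $\eps$ from $\bdy_\infty\OM$, it would need length at least $\eps/2$ within $\{\psi=1\}$. So it stays within $\eps$ of $\bdy_\infty\OM$. Its Levi length is less than $\eps$, which contradicts the choice of $\eps$.

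Choose $\delta_0\in(0,1)$ so small that the signed distance to $\bdy\OM$ and the nearest-point projection $\pi$ onto $\bdy\OM$ are smooth within distance $3\delta_0$ of $\bdy\OM$. Let $\chi$ be smooth on $\cl$, equal to $1$ on $\{\delta\leq\delta_0\}$ and to $0$ on $\{\delta\geq2\delta_0\}$. Then $u:=\chi\cdot(\varrho\circ\pi)$ is Lipschitz on $\cl$, and $u(\xi)\neq u(\eta)$. It remains to show that $u$ is disc-flat.

Let $\varphi\in\hol(\D;\OM)$, $z:=\varphi(0)$, $v:=\varphi'(0)$ and $H:=\hgt(\varphi)$. Since $Du(z;v)$ is bounded independently of $\varphi$, it suffices to bound it by a multiple of a fixed positive power of $H$ when $H$ is small. So let $H<\delta_0$, and put $p:=\pi(z)$ and $w:=d\pi(z)v$. Using the curve $t\mapsto\pi(z+tv)$, we get
\begin{equation}\label{E:Du}
 Du(z;v)\leq\mathfrak{s}(p;w)+\psi(p)\|w\|.
\end{equation}

In estimating the first term, we may take $r$ to be the signed distance. On $\{|\zeta|\leq1/2\}$, the function $r\circ\varphi$ has bounded $\smoo^4$-norm and $|r\circ\varphi|\leq H$. Its derivatives $\bdy_\zeta$ and $\bdy_\zeta\bdy_{\overline\zeta}$ at $0$ are $\bdy r(z)v$ and $\levi(r)(z;v)$. By Lemma~\ref{L:interp},
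\[
 |\bdy r(z)v|+|\levi(r)(z;v)|\lesssim H^{1/2}.
\]
Decompose $v$ and $w$ at $p$. As $\|z-p\|\leq H$, we get $\|v_N\|\lesssim H^{1/2}$. Since $d\pi(z)=d\pi(p)+O(H)$ and $d\pi(p)v_H=v_H$, we have $w=v_H+O(H^{1/2})$. Hence
\[
 \|w_N\|\lesssim H^{1/2}\quad\text{and}\quad\levi(r)(p;w_H)=\levi(r)(z;v)+O(H^{1/2}).
\]
It follows that $\mathfrak{s}(p;w)\lesssim H^{1/4}$.

Finally, the support of $\psi$ is a compact set of points of finite type. Cover it by finitely many neighbourhoods given by Proposition~\ref{P:type}. If $H$ is small and $\psi(p)\neq0$, then $z$ lies in one of them. So $\psi(p)\|w\|\lesssim H^a$ for a fixed $a>0$. By \eqref{E:Du}, $u$ is disc-flat.
\end{proof}

\begin{proof}[The proof of Theorem~\ref{T:visible}]
Let $u$ be given by Proposition~\ref{P:sep}, and put $\theta:=|u(\xi)-u(\eta)|/3$. Choose $V$ and $W$ so that $u$ is within $\theta$ of $u(\xi)$ on $V\cap\OM$ and within $\theta$ of $u(\eta)$ on $W\cap\OM$. By Proposition~\ref{P:vis}, all $(\lambda,\kappa)$-almost-geodesics from $V\cap\OM$ to $W\cap\OM$ meet a fixed $E_c$. As $\OM$ is pseudoconvex, $d=\delta$. So $E_c$ is relatively compact in $\OM$, by Proposition~\ref{P:env}.

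If $\OM$ is not a visibility domain, then for some $\lambda$ and $\kappa$ there is a sequence of $(\lambda,\kappa)$-almost-geodesics that eventually avoid every compact subset of $\OM$, and whose end-points converge to two distinct boundary points. By the last paragraph, these two points lie in the same Levi face.
\end{proof}

\begin{remark}\label{Rk:convex}
Suppose that $\OM$ is convex, and let $r$ be the signed distance. Its real Hessian $Q$ is positive semidefinite, and $Q(v_H,v_H)\leq4\levi(r)(\cdot\,;v_H)$. Hence $\|Qv\|\lesssim\mathfrak{s}(\cdot\,;v)$. Let $\mathbf n$ be the unit normal. Along a curve $\gamma$ in $\bdy\OM$ starting at $\xi$, both $\mathbf n(\gamma)$ and the Hermitian product $\langle\gamma-\xi,\mathbf n(\gamma)\rangle$ therefore vary by at most a multiple of the Levi length. So the Levi face of $\xi$ lies in the complex tangent hyperplane at $\xi$. Thus, for smooth convex domains, Theorem~\ref{T:smooth} refines the description of $T(F)$ in \cite{AR,Zi}.
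\end{remark}

\section{Wolff--Denjoy theorems}\label{S:WD}

As $\OM$ need not be taut, we need a substitute for Abate's dichotomy \cite{Ab}. The argument is essentially that of Ca{\l}ka \cite{Ca}.

\begin{lemma}\label{L:calka}
Let $\OM$ be a bounded domain and let $F\in\hol(\OM;\OM)$. If $(F^\nu)_{\nu\geq1}$ is not compactly divergent, then $F$ has a relatively compact orbit.
\end{lemma}
\begin{proof}
There are $z_j\to z\in\OM$ and $\nu_j\to\infty$ with $F^{\nu_j}(z_j)\to p\in\OM$. Since $F$ does not increase $\koba$, we have $F^{\nu_j}(z)\to p$. We may assume that $m_j:=\nu_{j+1}-\nu_j\to\infty$. Write $p_\nu:=F^\nu(p)$. Then
\[
 \koba(p_{m_j},p)\leq\koba(p,F^{\nu_j}(z))+\koba(F^{\nu_{j+1}}(z),p)\longrightarrow0.
\]
For fixed $l$, the sequence $\koba(p_\nu,p_{\nu+l})$ is non-increasing, and it tends to $\koba(p,p_l)$ along $\nu=m_j$. So it is constant:
\begin{equation}\label{E:isom}
 \koba(p_\nu,p_{\nu+l})=\koba(p,p_l)\quad\forall\nu,l\geq0.
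\end{equation}

Choose $\eps>0$ such that the closed Kobayashi ball $\mathcal B$ of radius $2\eps$ about $p$ is compact. We can then choose $N$ such that $\koba(p_{N+1},p)<\eps$, and such that every $p_\nu$ lying in $\mathcal B$ is at distance less than $\eps$ from one of $p_0,\dots,p_N$.

We claim that \emph{every} $p_\nu$ is at distance less than $\eps$ from one of $p_0,\dots,p_N$. Suppose that $\koba(p_\nu,p_i)<\eps$ with $i\leq N$. Then $\koba(p_{\nu+1},p_{i+1})<\eps$. If $i<N$, the claim holds for $\nu+1$. If $i=N$, then $p_{\nu+1}\in\mathcal B$, and the claim again holds for $\nu+1$.

So, for $\nu\geq N$, \eqref{E:isom} gives $p_{\nu-i}\in\mathcal B$ for some $i\leq N$. The orbit of $p$ therefore lies in the compact set $\bigcup_{i=0}^NF^i(\mathcal B)$.
\end{proof}

The proofs of the Wolff--Denjoy theorems in \cite{BZ,BM} treat unbounded and bounded orbits separately. In the bounded case, they lower the distance from the orbit to a compact set by applying a suitable iterate. We borrow that idea, but use two iterates, one for each of two supposed limit values. One of the two always works, so no division into cases is needed.

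\begin{proof}[The proof of Theorem~\ref{T:general}]
By Lemma~\ref{L:calka}, $(F^\nu)_{\nu\geq1}$ is compactly divergent. Let $u$ be disc-flat and put $x_\nu:=F^\nu(o)$. By Proposition~\ref{P:osc}, it suffices to show that the bounded sequence $u(x_\nu)$ converges.

Suppose that it has limit points $\alpha<\beta$, and put $\theta:=(\beta-\alpha)/7$. Let $c$ and $\mu$ be given by Corollary~\ref{C:gap}. Its conclusion persists if we decrease $c$, so we may assume that $o\in E:=E_c$. By Proposition~\ref{P:osc}, there are positive integers $m$ and $m'$ such that
\begin{equation}\label{E:two}
 u\circ F^m>\beta-\theta\quad\text{and}\quad u\circ F^{m'}<\alpha+\theta\quad\text{on }E.
\end{equation}
By the same proposition, applied to a set containing $x_m$ and $x_{m'}$, there is an $N$ such that
\[
 |u(x_{\nu+m})-u(x_{\nu+m'})|<\theta\quad\forall\nu\geq N.
\]

Fix $\nu\geq N$. If $u(x_{\nu+m})\leq\beta-3\theta$, put $l:=m$. Otherwise
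\[
 u(x_{\nu+m'})>\beta-4\theta=\alpha+3\theta,
\]
and we put $l:=m'$. In both cases, \eqref{E:two} gives
\[
 |u(x_{\nu+l})-u(F^l(y))|\geq2\theta\quad\forall y\in E.
\]
By Corollary~\ref{C:gap}, and because $F^l$ does not increase $\koba$,
\[
 \koba(x_{\nu+l},E)\leq\koba\big(F^l(x_\nu),F^l(y)\big)-\mu\leq\koba(x_\nu,y)-\mu\quad\forall y\in E.
\]
Take the infimum over $y$. We have shown that for every $\nu\geq N$ there is a $\nu'>\nu$ with
\[
 \koba(x_{\nu'},E)\leq\koba(x_\nu,E)-\mu.
\]
Repeating this more than $\koba(x_N,E)/\mu$ times, starting from $\nu=N$, produces a negative distance. This contradiction completes the proof.
\end{proof}

In the situation of Theorem~\ref{T:general}, $T(F)$ is thus a non-empty subset of $\bdy\OM$ on which every disc-flat function is constant.

\begin{proof}[The proof of Theorem~\ref{T:smooth}]
The two alternatives clearly exclude each other. If (1) fails, then by Theorem~\ref{T:general} the iterates are compactly divergent and no disc-flat function separates two points of $T(F)$. By Proposition~\ref{P:sep}, $T(F)$ lies in one Levi face.
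\end{proof}

\begin{proof}[The proof of Theorem~\ref{T:point}]
Let $V$ be the neighbourhood of $\xi$ given by Proposition~\ref{P:type}, and choose $s>0$ with $B(\xi,2s)\subset V$. Put
\[
 u(z):=\max(0,\ s-\|z-\xi\|).
\]
We have $Du(z;v)\leq\|v\|$ everywhere, and $Du(z;v)=0$ for $z\notin V$. So $u$ is disc-flat. By Theorem~\ref{T:general}, $u\circ F^\nu$ converges locally uniformly to a constant. Since $\xi\in T(F)$, this constant is $u(\xi)=s$. That is, $\|F^\nu-\xi\|\to0$ locally uniformly.
\end{proof}

\begin{proof}[The proof of Corollary~\ref{C:analytic}]
A compact real-analytic hypersurface in $\C^n$ contains no germ of a complex curve \cite{DF}, and is therefore of finite type at every point \cite{DA}. So, under either hypothesis, all boundary points are of finite type. If (1) fails, then $T(F)$ is a non-empty subset of $\bdy\OM$, and Theorem~\ref{T:point} gives (2). Clearly (1) and (2) cannot both hold.
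\end{proof}

\section{A family of examples}\label{S:ex}

Our maps factor through an analytic disc that has no radial limit at one point. This mechanism appears, for convex domains, in the work of Bracci and \"Okten \cite{BO1,BO2}. We choose the disc first and then fit the domain around it.

\begin{proof}[The proof of Theorem~\ref{T:examples}]
We write points of $\C^n$ as $(z,w)\in\C^{n-1}\times\C$.

\smallskip
\noindent\textbf{Step 1.} \emph{The disc.}
As $K$ is compact and connected, there is a sequence $(a_j)_{j\geq0}$ in $K$ with $a_j-a_{j-1}\to0$ that accumulates at every point of $K$. Define
\[
 g(w):=a_0+\sum_{j\geq1}\frac{a_j-a_{j-1}}{1+2^j(1-w)},\qquad w\in\D.
\]
Since $\rprt(1-w)>0$, the $j$-th denominator has modulus at least $\max(1,2^j|1-w|)$. So $g$ is holomorphic, and it is bounded away from $w=1$. Suppose that $2^{-k-1}<|1-w|\leq2^{-k}$. Comparing the $j$-th term with $a_j-a_{j-1}$ for $j\leq k$, and with $0$ for $j>k$, we get
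\begin{equation}\label{E:g}
 \|g(w)-a_k\|\leq2\sum_{j\geq1}2^{-|j-k|}\|a_j-a_{j-1}\|.
\end{equation}
The right-hand side tends to $0$ as $k\to\infty$. Hence $g$ is bounded on $\D$, and $\dist(g(w),K)\to0$ as $w\to1$.

\smallskip
\noindent\textbf{Step 2.} \emph{The domain.}
Let $(f_j)_{j\geq1}$ enumerate the polynomials on $\C^{n-1}$ with coefficients in $\mathbb Q+i\mathbb Q$ such that $\max_K|f_j|<1$. Let $\chi$ be a smooth convex function with $\chi=0$ on $(-\infty,1]$ and $\chi'>0$ on $(1,\infty)$. Each $\chi(|f_j|^2)$ vanishes near $K$. By Step~1, $\chi(|f_j\circ g|^2)$ is bounded on $\D$ and vanishes near $1$. So we can choose $\eps_j>0$ so small that
\[
 P:=\sum_j\eps_j\,\chi(|f_j|^2)
\]
converges locally uniformly with all derivatives, that $\sum_j\eps_j\chi'(|f_j|^2)|f_j|^2$ converges locally uniformly, and that
\begin{equation}\label{E:flat}
 P(g(w))\leq|1-w|^2/4\quad\forall w\in\D.
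\end{equation}

The function $P$ vanishes to infinite order on $K$. It tends to $\infty$ at infinity, because small multiples of the coordinates occur among the $f_j$. Moreover,
\begin{equation}\label{E:leviP}
 \levi(P)(z;v)\geq\sum_j\eps_j\,\chi'(|f_j(z)|^2)\,|f_j'(z)v|^2 .
\end{equation}
If $z\notin K$ and $v\neq0$, then polynomial convexity and a small perturbation give a $j$ with $|f_j(z)|>1$ and $f_j'(z)v\neq0$. So $P$ is plurisubharmonic, and strictly so off $K$. By Sard's theorem, after multiplying all the $\eps_j$ by a constant in $(0,1]$, we may assume that $1$ is a regular value of $P$.

Put $r(z,w):=|w|^2+P(z)-1$, and let $\OM$ be the component of $\{r<0\}$ containing $K\times\D$. It is a bounded pseudoconvex domain with smooth boundary. We have $\bdy_\infty\OM=K\times\bdy\D$, and all other boundary points are strongly pseudoconvex.

\smallskip
\noindent\textbf{Step 3.} \emph{The map.}
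Put
\[
 F(z,w):=\Big(g(w),\ \frac{1+w}{2}\Big).
\]
Since $|1+w|^2+|1-w|^2=2+2|w|^2$, \eqref{E:flat} gives $r(F(z,w))\leq(|w|^2-1)/2<0$. Let $z\in K$ and let $w$ be close to $1$. Then $(g(w),0)\in\OM$, and this point is joined to $F(z,w)$ by a segment in $\{r<0\}$. So the connected set $F(\OM)$ meets $\OM$, and hence $F(\OM)\subset\OM$.

We have $F^{\nu+1}(z,w)=(g(w_\nu),w_{\nu+1})$, where $w_\nu:=1-2^{-\nu}(1-w)$. By Step~1, $T(F)\subset K\times\{1\}$. For $w=0$, \eqref{E:g} gives $g(w_\nu)-a_\nu\to0$. Hence $T(F)=K\times\{1\}$.

\smallskip
\noindent\textbf{Step 4.} \emph{The Levi face.}
By Theorem~\ref{T:smooth}, $K\times\{1\}$ lies in one Levi face. By Definition~\ref{D:face}, this face is contained in $K\times\bdy\D$. It remains to show that $w$ is constant on it.

We have $\bdy P(z)v=\sum_j\eps_j\chi'(|f_j(z)|^2)\,\overline{f_j(z)}\,f_j'(z)v$. By the Cauchy--Schwarz inequality and \eqref{E:leviP}, $|\bdy P(z)v|^2\lesssim\levi(P)(z;v)$ for bounded $z$. Let $\gamma=(z(t),w(t))$ be a curve in $\bdy\OM$ within distance $1/2$ of $K\times\bdy\D$, so that $|w(t)|\geq1/2$. Since $\bdy r(\gamma)\gamma'=\overline ww'+\bdy P(z)z'$, and since $\levi(r)$ is positive semidefinite,
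\[
 |w'|\leq2|\bdy r(\gamma)\gamma'|+2|\bdy P(z)z'|\lesssim\|\gamma'_N\|+\levi(r)(\gamma;\gamma')^{1/2}\lesssim\mathfrak{s}(\gamma;\gamma').
\]
The variation of $w$ along $\gamma$ is thus at most a multiple of the Levi length of $\gamma$. So $w$ is constant on the face, which therefore equals $K\times\{1\}$.
\end{proof}

\end{document}
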